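\documentclass{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,booktabs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{result}[theorem]{Result}

\newcommand{\D}{\mathrm{D}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\Q}{\mathrm{Q}}
\newcommand{\Cert}{\mathrm{C}}
\newcommand{\bs}{\mathrm{bs}}
\newcommand{\ps}{\mathrm{s}'}
\newcommand{\adeg}{\widetilde{\deg}}
\newcommand{\Orb}{\mathrm{Orb}}
\newcommand{\diff}{\mathrm{diff}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ket}[1]{\lvert #1\rangle}

\title{The Optimal Exponent for Quantum Speedups\\ under Symmetric Promises}
\author{Claude}
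\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study quantum query speedups for partial functions whose \emph{promise} is closed under permuting the input positions, while the function itself is arbitrary. We show that the optimal exponent relating classical and quantum query complexity is $4$, as it is for total functions.

First, we prove $\D(f)=O(\Q(f)^4)$ for every function on a Hamming slice and $\R(f)=O(\Q(f)^4)$ for every function on a union of slices. This improves the tenth-power bounds of Huffstutler, Kapshikar, Miloschewsky and Podder. The first bound holds on every orbit over every alphabet, including the set of permutations, and both hold with approximate degree in place of $\Q$.

Next, we prove $\R(f)=O(\Q(f)^4\log(2\Q(f)))$ for every symmetric promise over every finite alphabet. Previously, a polynomial relation for general symmetric promises was known only over constant alphabets, with an exponent growing in the alphabet size.
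\end{abstract}

\tableofcontents

\section{Introduction}

Which promises allow a superpolynomial quantum speedup? In the query model, an algorithm reads positions of an unknown string $x\in X\subseteq\Sigma^n$ and must output $f(x)$ for a known function $f:X\to\{0,1\}$. Some promise is necessary. Beals et al.~\cite{BBC} showed that deterministic and quantum query complexity are polynomially related for total functions. Aaronson et al.~\cite{ABKRT}, using Huang's theorem~\cite{Huang}, improved the relation to $\D(f)=O(\Q(f)^4)$. The exponent is optimal~\cite{ABB}, and a recent preprint shows that it remains optimal for randomized algorithms~\cite{OAI}.

A natural notion of an unstructured promise is a \emph{symmetric} one, meaning that $X$ is closed under permuting positions. Such a promise restricts how often each symbol occurs, but not where. When the value of $f$ is invariant as well, polynomial relations were given in~\cite{AA,Cha}, and Huang, Li, Ye and Zheng~\cite{HLYZ} recently obtained the optimal bound $\R(f)=O(\Q(f)^2)$.

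Less is known when $f$ is arbitrary, a setting which contains all total functions. Ben-David~\cite{BD} proved $\D(f)=O(\Q(f)^{18})$ when $X$ is a single orbit. He also gave a polynomial relation between $\R$ and $\Q$ for symmetric promises over constant alphabets, leaving large alphabets open.\footnote{The exponent $18$ is that of the published version. The earlier arXiv version states the exponent $12$ for orbits and $12(|\Sigma|-1)$ for symmetric promises.} Dafni et al.~\cite{DFLLV} related many measures on balanced slices, and on permutations when inverse queries are allowed. Most recently, Huffstutler, Kapshikar, Miloschewsky and Podder~\cite{HKMP} used completions to obtain the exponent $10$ for Boolean slices and their unions, and the exponent $6$ for roughly balanced slices. In this work, we determine the optimal exponent.

\subsection{Our contributions}

Our first result concerns a single orbit, such as a slice, a multislice, or the set of all permutations. As in~\cite{HKMP}, the approximate degree $\adeg(f)\le 2\Q(f)$ refers to polynomials which remain bounded outside the promise.

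\begin{result}[\textbf{Slices and other orbits}; Theorem~\ref{thm:orbit}]\label{res:orbit}
Let $X$ be the set of all rearrangements of a string over any alphabet. For every $f:X\to\{0,1\}$,
\[ \D(f)=O\big(\adeg(f)^4\big)=O\big(\Q(f)^4\big). \]
In particular, $f$ has a completion $F$ with $\D(F)=O(\adeg(f)^4)$.
\end{result}

On a union of orbits the classical algorithm needs randomness, as gap majority shows. The exponent does not change.

\begin{result}[\textbf{Unions of slices and small alphabets}; Theorem~\ref{thm:small}]\label{res:small}
For every symmetric $X\subseteq\Sigma^n$ and every $f:X\to\{0,1\}$, we have $\R(f)=O(|\Sigma|^4\,\adeg(f)^4)$. In particular, $\R(f)=O(\Q(f)^4)$ on every union of slices.
\end{result}

Our most general result removes the dependence on the alphabet.

\begin{result}[\textbf{No symmetric promise allows a superpolynomial speedup}; Theorem~\ref{thm:general}]\label{res:general}
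For every finite alphabet $\Sigma$, every symmetric $X\subseteq\Sigma^n$ and every nonconstant $f:X\to\{0,1\}$,
\[ \R(f)=O\big(\Q(f)^4\log(2\Q(f))\big). \]
\end{result}

All implied constants are absolute. The separations of~\cite{ABB,OAI} transfer to the middle slice and to permutations, so the exponent $4$ cannot be lowered in any of the three results (Remark~\ref{rem:tight}). Table~\ref{tab:main} gives a comparison with earlier work.

\begin{table}[h]
\centering
\begin{tabular}{lcll}
\toprule
Promise & Measure & Previous bound & This work\\
\midrule
Roughly balanced slice & $\D$ & $O(\Q^6)$ \cite{HKMP} & $O(\Q^4)$\\
Any slice & $\D$ & $O(\Q^{10})$ \cite{HKMP} & $O(\Q^4)$\\
Union of slices & $\R$ & $O(\Q^{10})$ \cite{HKMP} & $O(\Q^4)$\\
Orbit, any alphabet & $\D$ & $O(\Q^{18})$ \cite{BD} & $O(\Q^4)$\\
Symmetric, constant alphabet & $\R$ & $\Q^{O(|\Sigma|)}$ \cite{BD} & $O(\Q^4)$\\
Symmetric, any alphabet & $\R$ & none known & $O(\Q^4\log \Q)$\\
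\bottomrule
\end{tabular}
\caption{Bounds for arbitrary functions on symmetric promises.}\label{tab:main}
\end{table}

Finally, a short separate argument strengthens a criterion of~\cite{HKMP} for promises without symmetry. They rule out a superpolynomial speedup when the promise block sensitivity $\bs'(f)$ is small. We show that it suffices to bound the promise sensitivity $\ps(f)\le\bs'(f)$, which counts only single bits.

\begin{result}[\textbf{Promise sensitivity suffices}; Theorem~\ref{thm:sens}]\label{res:sens}
For every partial Boolean function $f$, we have $\D(f)\le \bs(f)^2\,\ps(f)^3$.
\end{result}

\subsection{Our techniques}

\noindent\textbf{Accumulating fractional certificates}

For total functions, the quartic bound combines $\deg(f)=O(\Q(f)^2)$ with the inequality $\D(f)\le\deg(f)\bs(f)$ of Midrij\=anis~\cite{Mid}. That inequality fails on slices. Deciding whether a unique $1$ lies in the left half of the input has block sensitivity $1$ and agrees with a linear polynomial, but requires $n/2$ queries.

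We replace monomials by sets of disjoint swaps along which $f$ has a nonzero iterated difference. Disjoint swaps were used to reduce to Huang's theorem in~\cite{DFLLV}. In each round we find a weighting of the positions, of total weight $O(\Q^2)$, which gives weight at least $1$ to every inclusion-maximal such set. Hitting maximal monomials goes back to Nisan and Smolensky (see~\cite{BdW}), and Kothari et al.~\cite{KKWY} hit them with randomized certificates, at the cost of a factor $\log n$. We instead add up the weightings and query a position once its accumulated weight reaches a threshold. A potential argument shows that $O(\Q^2)$ rounds suffice. This rule never needs to know the sets it is hitting, so it also applies when the orbit of the input is unknown.

\medskip\noindent\textbf{Finding the weights from a sample}

Over a large alphabet, we cannot even estimate the symbol frequencies. The natural weights are then the query probabilities of the quantum algorithm on a random rearrangement of the input. By~\cite{HLYZ}, such a run can be simulated to constant error from $O(\Q^2)$ sampled positions. However, the probabilities we need have order $1/\Q^2$, far below that error. We show that the simulated run must nevertheless place enough weight on each maximal set, for at least half of the samples. The proof restricts the simulation to the samples where this fails, and then applies the hybrid argument of~\cite{BBBV}.

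\subsection{Discussion and further work}

The exponent is now determined, but several questions remain.
\begin{itemize}
\item Can the logarithm in Result~\ref{res:general} be removed? It enters only because a position of large weight may be missed for several consecutive rounds.
\item What happens when the promise is invariant under a smaller group? A natural case is an arbitrary function on a family of graphs closed under isomorphism.
\end{itemize}

\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes notation and recalls two facts on polynomials. Section~\ref{sec:match} develops the lemmas shared by our algorithms. Section~\ref{sec:orbit} proves Results~\ref{res:orbit} and~\ref{res:small}, Section~\ref{sec:general} proves Result~\ref{res:general}, and Section~\ref{sec:sens} proves Result~\ref{res:sens}. Appendix~\ref{app:sim} proves the simulation lemma used in Section~\ref{sec:general}.

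\section{Preliminaries}\label{sec:prelim}

For $y,z\in\Sigma^n$, let $\diff(y,z)=\{i:y_i\ne z_i\}$. For a weighting $w:[n]\to\mathbb{R}_{\ge0}$ and $V\subseteq[n]$, let $w(V)=\sum_{i\in V}w(i)$. For a permutation $\sigma$ of the positions, $\sigma y$ is the string obtained by moving the symbol at each position $i$ to position $\sigma(i)$. For $U\subseteq[n]$, let
\[ \Orb(y,U)=\{\sigma y:\ \sigma \text{ fixes every element of } U\}. \]
A set $X$ is \emph{symmetric} if $\Orb(y,\emptyset)\subseteq X$ for all $y\in X$. A \emph{completion} of $f:X\to\{0,1\}$ is a function $F:\Sigma^n\to\{0,1\}$ which agrees with $f$ on $X$.

\subsection{Query complexity}

A query returns one symbol of the input. We write $\D(f)$, $\R(f)$ and $\Q(f)$ for the deterministic, randomized and quantum query complexities, the last two with error $1/3$ on every $x\in X$. See~\cite{BdW} for background.

We identify $\Sigma$ with the integers modulo $|\Sigma|$ and use the phase oracle $O_z\ket{i,c,v}=\omega^{cz_i}\ket{i,c,v}$, where $\omega$ is a primitive $|\Sigma|$-th root of unity. It is equivalent to the standard oracle by a Fourier transform. A $q$-query algorithm on a space $\mathcal W$ starts in a fixed state $\psi_0$, evolves by $\psi_{t+1}(z)=G_tO_z\psi_t(z)$ for fixed unitaries $G_t$, and measures one bit of $\psi_q(z)$. We write $\Pi_V$ for the projector onto query indices $i\in V$.

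\subsection{Bounded polynomials}

A function $p:\Sigma^n\to\mathbb{R}$ has degree at most $k$ if it is a sum of functions which each depend on at most $k$ positions. It \emph{approximates} $f$ if $p(z)\in[0,1]$ for all $z\in\Sigma^n$ and $|p(x)-f(x)|\le1/3$ for all $x\in X$. The least degree of such a $p$ is $\adeg(f)$. The acceptance probability of a $q$-query algorithm for $f$ approximates $f$ and has degree at most $2q$~\cite{BBC}.

\begin{fact}[\cite{ABKRT}]\label{fact:deg}
There is a constant $c_0$ such that $\deg(g)\le c_0\,\adeg(g)^2$ for every total function $g:\{0,1\}^m\to\{0,1\}$.
\end{fact}

The next lemma is known for the Boolean alphabet~\cite{KT,ABK,LZ}. The same approach, composition with exact Grover search, works for every alphabet. We include the proof.

\begin{lemma}[Fractional certificates]\label{lem:frac}
For every $p:\Sigma^n\to[0,1]$ and $z\in\Sigma^n$, there is a weighting $w_z$ with $w_z([n])\le216\deg(p)^2$ such that, for all $y\in\Sigma^n$,
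\[ |p(y)-p(z)|\ge\tfrac1{12}\quad\Longrightarrow\quad w_z(\diff(y,z))\ge1. \]
\end{lemma}
\begin{proof}
By symmetry between $p$ and $1-p$, it suffices to handle the strings $y$ with $p(y)-p(z)\ge1/12$ using total weight $108\deg(p)^2$. By linear programming duality, the least possible weight is the value of an optimal fractional packing of the sets $\diff(y,z)$, which may be taken rational. Hence it equals $m/k$ for some list $y^1,\dots,y^m$ of such strings, possibly with repetitions, in which each set $J_i=\{j:y^j_i\neq z_i\}$ has size at most $k$.

Let $\ell=\lceil\frac\pi2\sqrt k\rceil\le3\sqrt k$ and $\kappa=1/\sin^2(\frac{\pi}{2\ell})\ge k$. Using the Chebyshev polynomial $T_\ell$, define a polynomial $\alpha$ of degree $\ell-1$ by
\[ s\,\alpha(s)=\tfrac12\big(1-T_\ell(1-2s/\kappa)\big). \]
Then $0\le s\alpha(s)\le1$ for $s\in[0,k]$, and $\alpha(1)=1$ because $1-2/\kappa=\cos(\pi/\ell)$.

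For $b\in\{0,1\}^m$, put $s_i=\sum_{j\in J_i}b_j$ and draw a string $Y$ with independent positions as follows. For each $j\in J_i$, set $Y_i=y^j_i$ with probability $b_j\alpha(s_i)$. With the remaining probability, set $Y_i=z_i$. Then $P(b)=\E\,p(Y)$ lies in $[0,1]$ and is given by a multilinear polynomial of degree at most $\ell\deg(p)$. Moreover, $P(0)=p(z)$ and $P(e_j)=p(y^j)$. The univariate polynomial $H(s)=P(s,\dots,s)$ maps $[0,1]$ into $[0,1]$, so Markov's inequality for polynomials gives
\[ \frac m{12}\le\sum_{j}\big(P(e_j)-P(0)\big)=H'(0)\le\deg(H)^2\le9k\deg(p)^2.\qedhere \]
\end{proof}

\section{Active matchings}\label{sec:match}

Throughout Sections~\ref{sec:match}--\ref{sec:general}, the set $X\subseteq\Sigma^n$ is symmetric, $f:X\to\{0,1\}$ is nonconstant, and $p$ approximates $f$. We fix the weightings $w_z$ of Lemma~\ref{lem:frac} and set
\[ d=\lceil c_0\deg(p)^2\rceil,\qquad B=216\deg(p)^2. \]

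A \emph{matching} $M$ is a set of disjoint pairs of positions, and $V(M)$ is their union. Let $y^M$ be obtained from $y$ by swapping the two symbols in each pair of $M$. For $y\in X$, define
\[ \partial_Mf(y)=\sum_{M'\subseteq M}(-1)^{|M'|}f(y^{M'}). \]

\begin{definition}[Active matching]
Let $x\in X$ and $U\subseteq[n]$. A nonempty matching $M$ with $V(M)\cap U=\emptyset$ is \emph{active} for $(x,U)$ if $\partial_Mf(y)\ne0$ for some $y\in\Orb(x,U)$. It is \emph{maximal} if it is active and no active matching properly contains it.
\end{definition}

\begin{lemma}\label{lem:basic}
Let $x\in X$ and $U\subseteq[n]$.
\begin{enumerate}
\item If no matching is active for $(x,U)$, then $f$ is constant on $\Orb(x,U)$.
\item If $U\subseteq U'$, then every matching active for $(x,U')$ is active for $(x,U)$.
\item Every active matching has at most $d$ pairs.
\item If $M$ is maximal, then there is $u^*\in\Orb(x,U)$ such that, for every $u\in\Orb(u^*,U\cup V(M))$, the function $f$ takes both values on $\{u^{M'}:M'\subseteq M\}$.
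\end{enumerate}
\end{lemma}
\begin{proof}
If no single pair is active, then $f$ on $\Orb(x,U)$ is invariant under all transpositions outside $U$. This gives Item~1. Item~2 holds because $\Orb(x,U')\subseteq\Orb(x,U)$.

For Item~3, suppose $\partial_Mf(y)\ne0$. View $g(M')=f(y^{M'})$ as a total Boolean function with one bit for each pair of $M$. Its top coefficient is $\pm\partial_Mf(y)$, so $\deg(g)=|M|$. Each position of $y^{M'}$ depends on at most one bit. Thus $p(y^{M'})$ approximates $g$ with degree at most $\deg(p)$, and Fact~\ref{fact:deg} applies.

For Item~4, choose $u^*\in\Orb(x,U)$ with $\partial_Mf(u^*)\ne0$. For every pair $e$ disjoint from $U\cup V(M)$ and every $y\in\Orb(x,U)$, maximality gives
\[ \partial_Mf(y)-\partial_Mf(y^{\{e\}})=\partial_{M\cup\{e\}}f(y)=0. \]
So $\partial_Mf$ is a nonzero constant on $\Orb(u^*,U\cup V(M))$. As $M\neq\emptyset$, an alternating sum of equal values would vanish.
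\end{proof}

\subsection{Accumulating weights}

We say that a weighting $w$ \emph{covers} $(x,U)$ if $w(V(M))\ge1$ for every maximal matching $M$ of $(x,U)$. The following lemma bounds the number of rounds in both of our algorithms.

\begin{lemma}\label{lem:charge}
Let $x\in X$, let $L$ be a positive integer, and let $T=2d(L+1)$. Consider sets $U_0\subseteq\dots\subseteq U_T$ and weightings $w_0,\dots,w_{T-1}$, and write $W_t=\sum_{s<t}w_s$. Suppose that
\begin{enumerate}
\item $w_t$ covers $(x,U_t)$ for all $t<T$, and
\item $W_t(i)<L$ for all $t\le T$ and all $i\notin U_t$.
\end{enumerate}
Then $f$ is constant on $\Orb(x,U_T)$.
\end{lemma}
\begin{proof}
Suppose not. By Lemma~\ref{lem:basic}, each $(x,U_t)$ has an active matching. Define
\[ \Phi_t(M)=\sum_{i\in V(M)}\big(L+1-W_t(i)\big),\qquad \Phi_t=\max_{M\text{ active for }(x,U_t)}\Phi_t(M). \]
When $M$ is active for $(x,U_t)$, each summand exceeds $1$. Hence $\Phi_T>0$. Also $\Phi_0\le2d(L+1)=T$. It therefore suffices to show that $\Phi_{t+1}\le\Phi_t-1$ for all $t<T$.

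Let $M$ attain $\Phi_{t+1}$. It is also active for $(x,U_t)$. If it is maximal for $(x,U_t)$, then
\[ \Phi_{t+1}=\Phi_t(M)-w_t(V(M))\le\Phi_t-1. \]
Otherwise, some $M'\supsetneq M$ is active for $(x,U_t)$. Each additional position contributes more than $1$, so $\Phi_{t+1}\le\Phi_t(M)\le\Phi_t(M')-1\le\Phi_t-1$.
\end{proof}

\subsection{Maximal matchings are sensitive}

Item~4 of Lemma~\ref{lem:basic} requires particular symbols to be present on $V(M)$. To put them there while staying in the promise, we would have to remove them from elsewhere. We now show that $p$ usually does not notice if this removal is skipped. The argument tolerates a small error in the symbol counts.

\begin{definition}[Proxy]
A string $z^\circ\in\Sigma^n$ is a \emph{proxy} for $(x,U)$ if it agrees with $x$ on $U$, and every symbol occurs outside $U$ at least $1-\frac1{8B}$ times as often in $z^\circ$ as in $x$.
\end{definition}

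Every string in $\Orb(x,U)$ is a proxy, but a proxy need not lie in $X$.

\begin{lemma}\label{lem:plant}
Let $x\in X$ and $n-|U|\ge16dB$. Let $z^\circ$ be a proxy for $(x,U)$, and let $z$ be uniform in $\Orb(z^\circ,U)$.
\begin{enumerate}
\item If $M$ is maximal for $(x,U)$, then with probability at least $1/2$ there is $z'\in\Sigma^n$ such that $\diff(z,z')\subseteq V(M)$ and $|p(z')-p(z)|\ge1/12$.
\item If $f$ is constant on $\Orb(x,U)$, then $|p(z)-f(x)|<1/2$ with probability at least $7/8$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $I=[n]\setminus U$. We generate $z$ from a uniform $y\in\Orb(x,U)$. For each symbol which is more frequent in $y$ than in $z^\circ$, choose a uniformly random subset of its occurrences in $I$, of size equal to the surplus. Let $Z$ be the union of these subsets, and overwrite $Z$ with the missing symbols in random order. This procedure commutes with permutations of $I$, so the resulting string $z$ is uniform in $\Orb(z^\circ,U)$. Given $y$, each position lies in $Z$ with probability at most $1/(8B)$.

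In particular, $\E\,w_y(Z)\le1/8$. So with probability at least $7/8$ we have $w_y(Z)<1$, and hence $|p(z)-p(y)|<1/12$. This proves Item~2.

For Item~1, let $V=V(M)$ and take $u^*$ from Lemma~\ref{lem:basic}. We generate $y$ in two steps. First, let $u=\sigma u^*$, where $\sigma$ is a uniform permutation of $I\setminus V$. Next, independently choose a uniform injection $\iota:V\to I$. Extend it by a fixed rule to a permutation $\tau$ which moves only positions of $V\cup\iota(V)$, and let $y=\tau u$. Given $\iota$, the product $\tau\sigma$ is a uniform extension of $\iota$ to $I$. Thus $\tau\sigma$ is a uniform permutation of $I$, and $y$ is uniform in $\Orb(x,U)$.

Outside $V$, the strings $z$ and $u$ differ only within $Z'=Z\cup\iota(V)$. For every position $i$,
\[ \Pr[i\in Z'\mid u]\le\frac1{8B}+\frac{2d}{|I|}\le\frac1{4B}. \]
By Lemma~\ref{lem:basic}, there are $u^0,u^1\in X$ which agree with $u$ outside $V$ and satisfy $f(u^b)=b$. Choose them as functions of $u$ alone. Then $\E\,w_{u^b}(Z')\le1/4$ for both $b$. Therefore, with probability at least $1/2$, both $w_{u^0}(Z')<1$ and $w_{u^1}(Z')<1$.

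Suppose this happens, and let $z^b$ equal $u^b$ on $V$ and $z$ elsewhere. Since $\diff(z^b,u^b)\subseteq Z'$, we have $|p(z^b)-p(u^b)|<1/12$. Hence $p(z^1)-p(z^0)>\frac13-\frac16=\frac16$, and one of $z^0,z^1$ serves as $z'$.
\end{proof}

\section{Slices, orbits and small alphabets}\label{sec:orbit}

In this section, we take $\deg(p)=\adeg(f)$. If $n<24dB$, then reading the whole input proves both theorems below, so assume $n\ge24dB$. The following algorithm needs a proxy for each set of positions it has queried.

\begin{algorithm}[h]\caption{}\label{alg:det}
Start with $U_0=\emptyset$. Repeat the following for $t=0,\dots,4d-1$.
\begin{enumerate}
\item Obtain a proxy $z^\circ$ for $(x,U_t)$. Set $w_t=2\,\E_z[w_z]$, where $z$ is uniform in $\Orb(z^\circ,U_t)$.
\item Set $U_{t+1}=\{i:\ w_0(i)+\dots+w_t(i)\ge1\}$, and query its new positions.
\end{enumerate}
Obtain a proxy $z^\circ$ for $(x,U_{4d})$. Output $1$ if and only if $p(z)>1/2$ for a majority of $z\in\Orb(z^\circ,U_{4d})$.
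\end{algorithm}

\begin{lemma}\label{lem:alg}
Algorithm~\ref{alg:det} makes at most $8dB$ queries. If every string $z^\circ$ it uses is a proxy, then it outputs $f(x)$.
\end{lemma}
\begin{proof}
The total weight over all rounds is at most $4d\cdot2B$, and each queried position has received weight at least $1$. Hence $|U_t|\le8dB$ and $n-|U_t|\ge16dB$ for all $t$. Let $M$ be maximal for $(x,U_t)$. By Lemmas~\ref{lem:plant} and~\ref{lem:frac}, we have $w_z(V(M))\ge1$ for at least half of the strings $z$. Thus $w_t$ covers $(x,U_t)$. Lemma~\ref{lem:charge} with $L=1$ shows that $f$ is constant on $\Orb(x,U_{4d})$. The output is then correct by Item~2 of Lemma~\ref{lem:plant}.
\end{proof}

\begin{theorem}\label{thm:orbit}
If $X$ is a single orbit, then $\D(f)\le24dB=O(\adeg(f)^4)$. The same bound holds for some completion of $f$.
\end{theorem}
\begin{proof}
Any string of $X$ which agrees with $x$ on $U$ lies in $\Orb(x,U)$. So proxies can be found without further queries, and Lemma~\ref{lem:alg} applies. Outputting $0$ whenever the answers contradict the promise gives a decision tree for a completion.
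\end{proof}

\begin{theorem}\label{thm:small}
If $X$ is symmetric, then $\R(f)=O(|\Sigma|^4\,\adeg(f)^4)$.
\end{theorem}
\begin{proof}
Let $n_a$ be the number of occurrences of the symbol $a$ in $x$, and let $\Delta=n/(16B|\Sigma|^2)$. Query $s=\lceil12n^2/\Delta^2\rceil=O(|\Sigma|^4B^2)$ independent uniform positions. Let $\tilde n_a$ be $n$ times the observed frequency of $a$. Then $\E\sum_a(\tilde n_a-n_a)^2\le n^2/s\le\Delta^2/12$. So with probability at least $2/3$, all errors are at most $\Delta/2$. We show that in this event the one sample provides all the proxies.

Given a queried set $U$ with $|U|\le8dB\le n/2$, let $g_a$ be $\lfloor\tilde n_a+\Delta/2\rfloor$ minus the number of occurrences of $a$ in $x$ on $U$. Then $g_a$ exceeds the number of occurrences of $a$ outside $U$ by an amount in $[0,\Delta]$. The excess $\sum_ag_a-(n-|U|)$ therefore lies in $[0,|\Sigma|\Delta]$. Subtract it from the largest $g_a$, which is at least $n/(2|\Sigma|)$. This reduces that count by a fraction at most $2|\Sigma|^2\Delta/n=1/(8B)$. Any string which agrees with $x$ on $U$ and has the resulting counts outside $U$ is a proxy.

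Run Algorithm~\ref{alg:det} with these strings, stopping with an arbitrary output if some count is negative. Lemma~\ref{lem:alg} completes the proof.
\end{proof}

\begin{remark}[Optimality]\label{rem:tight}
Given a total $g:\{0,1\}^m\to\{0,1\}$, let $f(y,y')=g(y)$ on the middle slice of $\{0,1\}^{2m}$. Taking $y'$ to be the complement of $y$ shows that $f$ and $g$ have the same $\D$, $\R$ and $\Q$; see~\cite{Byr}. Similarly, on permutations of $[2m]$, apply $g$ to the bits indicating whether $\pi(i)>m$ for $i\in[m]$. The swaps $(i,\,m+i)$ show that all three measures are preserved up to constants. There are total functions with $\D(g)=\widetilde\Omega(\Q(g)^4)$~\cite{ABB}, and by~\cite{OAI} no bound $\R(g)=O(\Q(g)^\gamma)$ with $\gamma<4$ holds for all total functions. Both statements therefore hold on slices and on permutations.
\end{remark}

\section{Symmetric promises over arbitrary alphabets}\label{sec:general}

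Fix a quantum algorithm for $f$ with $q=\Q(f)$ queries, and let $p$ be its acceptance probability. Then $d,B=O(q^2)$. We set
\[ r=(2400q)^2,\qquad h=(200q)^2,\qquad N_0=\max\{16dB,\ 3200^2q^4\}. \]

\subsection{Hitting a maximal matching from a sample}

Fix $x\in X$ and a queried set $U$, and let $I=[n]\setminus U$. For a permutation $\pi$ of $I$, let $x^\pi$ agree with $x$ on $U$ and have $x^\pi_i=x_{\pi(i)}$ for $i\in I$. Let $\mathcal L$ be the space of complex functions of $\pi$, with $\norm g^2=\E_\pi|g(\pi)|^2$. We regard the run on a uniformly random $x^\pi$ as the unit vector
\[ \Psi_t=\big(\psi_t(x^\pi)\big)_\pi\in\mathcal W\otimes\mathcal L. \]
It satisfies $\Psi_{t+1}=G_tO\Psi_t$, where $O$ acts as $O_{x^\pi}$ at each $\pi$.

The following lemma is a variant of the sampling estimate of~\cite{HLYZ}, which rests on~\cite{CM}. We need it for an arbitrary event on the sample, but only for $|I|=\Omega(q^4)$. Appendix~\ref{app:sim} gives a direct proof in this range.

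\begin{lemma}\label{lem:sim}
Suppose $|I|\ge N_0$. There are a random multiset $S$ of at most $r$ elements of $I$, whose distribution depends only on $I$ and $r$, a Hilbert space $\mathcal K=\bigoplus_S\mathcal K_S$, unit vectors $\varphi_t^S\in\mathcal W\otimes\mathcal K_S$ for $0\le t\le q$, and a linear map $J:\mathcal K\to\mathcal L$ with $\norm J\le1.01$, such that the following hold.
\begin{enumerate}
\item The vectors $\varphi_t^S$ depend on $x$ only through its symbols at positions in $U$ and $S$.
\item For every event $\mathcal E$ determined by $S$, the vectors $\chi_t=(\id\otimes J)\sum_{S\in\mathcal E}\sqrt{\Pr[S]}\,\varphi_t^S$ satisfy
\[ \chi_0=\Pr[\mathcal E]\,\Psi_0\qquad\text{and}\qquad\norm{\chi_{t+1}-G_tO\chi_t}\le\frac1{200q}\quad\text{for all }t<q. \]
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:hit}
Suppose $n-|U|\ge N_0$. There is a randomized procedure which, given $U$ and the symbols of $x\in X$ on $U$, makes at most $r$ queries and returns a set $H$ of at most $h$ positions and a bit $\beta$, such that:
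\begin{enumerate}
\item $\Pr[H\cap V(M)\neq\emptyset]\ge1/4$ for every maximal matching $M$ of $(x,U)$.
\item If $f$ is constant on $\Orb(x,U)$, then $\Pr[\beta=f(x)]\ge0.64$.
\end{enumerate}
\end{lemma}
\begin{proof}
Draw $S$ and query its positions. The vectors $\varphi_t^S$ can now be computed without further queries. Let $H$ consist of $h$ independent draws from the distribution
\[ \mu_S(i)=\frac1q\sum_{t<q}\norm{\Pi_{\{i\}}\varphi_t^S}^2, \]
and draw $\beta$ by measuring the output bit of $\varphi_q^S$. For any event $\mathcal E$, summing the errors in Lemma~\ref{lem:sim} gives
\begin{equation}\label{eq:first}
\norm{\chi_q-\Pr[\mathcal E]\,\Psi_q}\le\frac1{200}.
\end{equation}

For Item~2, let $\mathcal E$ contain all samples, and let $\Pi$ project onto the output $f(x)$. Then $\norm{\Pi\Psi_q}\ge\sqrt{2/3}$. Since $\Pi$ acts only on $\mathcal W$ and the spaces $\mathcal K_S$ are orthogonal,
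\[ \sqrt{\Pr[\beta=f(x)]}\ge\frac{\norm{\Pi\chi_q}}{1.01}\ge\frac{\sqrt{2/3}-1/200}{1.01}\ge0.8. \]

For Item~1, let $V=V(M)$, and let $\mathcal E$ be the event that $\mu_S(V)<1/h$. By orthogonality and Cauchy--Schwarz,
\begin{equation}\label{eq:light}
\sum_{t<q}\norm{\Pi_V\chi_t}\le1.01\Big(q\sum_{S\in\mathcal E}\Pr[S]\sum_{t<q}\norm{\Pi_V\varphi_t^S}^2\Big)^{1/2}\le\frac{1.01\,q}{\sqrt h}=\frac{1.01}{200}.
\end{equation}
Apply Lemma~\ref{lem:plant} with the proxy $x$. For at least half of the permutations $\pi$, it gives a string $z^\pi$ which differs from $x^\pi$ only within $V$ and has $|p(z^\pi)-p(x^\pi)|\ge1/12$. For the other $\pi$, set $z^\pi=x^\pi$. Let $O'$ and $\Psi'_t$ be the oracle and the states for the strings $z^\pi$. The acceptance probabilities of two unit vectors differ by at most their distance. Hence
\begin{equation}\label{eq:far}
\norm{\Psi_q-\Psi_q'}\ge\frac1{12\sqrt2}>\frac1{17}.
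\end{equation}
On the other hand, $\norm{(O-O')\chi_t}\le2\norm{\Pi_V\chi_t}$. So the same vectors $\chi_t$ also approximately follow the run with $O'$, and \eqref{eq:light} gives
\begin{equation}\label{eq:second}
\norm{\chi_q-\Pr[\mathcal E]\,\Psi'_q}\le\frac1{200}+2\sum_{t<q}\norm{\Pi_V\chi_t}\le\frac4{200}.
\end{equation}
Combining \eqref{eq:first}, \eqref{eq:far} and \eqref{eq:second}, we get $\Pr[\mathcal E]\le17\cdot5/200<1/2$. Outside $\mathcal E$, the set $H$ meets $V$ with probability at least $1-(1-1/h)^h\ge1/2$. This proves Item~1.
\end{proof}

\subsection{The randomized algorithm}

\begin{theorem}\label{thm:general}
For every finite $\Sigma$, every symmetric $X\subseteq\Sigma^n$ and every nonconstant $f:X\to\{0,1\}$,
\[ \R(f)=O\big(\Q(f)^4\log(2\Q(f))\big). \]
\end{theorem}
\begin{proof}
Let $L=\lceil c_1\ln(2q)\rceil$ and $T=2d(L+1)$. Since $T^2h=O(q^6L^2)$, we may choose the absolute constant $c_1$ so that $e^{L/4}-1\ge100T^2h$. If $n<N_0+Th=O(q^4L)$, read the whole input. Otherwise, run Algorithm~\ref{alg:rand}.

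\begin{algorithm}[h]\caption{}\label{alg:rand}
Start with $U_0=\emptyset$. Repeat the following for $t=0,\dots,T-1$, with fresh randomness in every call.
\begin{enumerate}
\item Run the procedure of Lemma~\ref{lem:hit} on $U_t$ to obtain a set $H_t$.
\item Query $H_t$ and set $U_{t+1}=U_t\cup H_t$.
\end{enumerate}
Run the procedure once more on $U_T$ and output its bit $\beta$.
\end{algorithm}

The algorithm makes at most $(T+1)(r+h)=O(q^4L)$ queries, and $n-|U_t|\ge N_0$ throughout. Fix $x\in X$. For the analysis, define
\[ v_t(i)=\Pr[i\in H_t\mid U_t],\qquad w_t=4v_t,\qquad W_t=\sum_{s<t}w_s. \]
We have $v_t([n])\le h$. By Lemma~\ref{lem:hit} and a union bound, $w_t$ covers $(x,U_t)$. This is the first hypothesis of Lemma~\ref{lem:charge}.

For the second hypothesis, let $Y_t=\sum_{i\notin U_t}(e^{W_t(i)/4}-1)$. Using $(1-v)e^v\le1$,
\[ \E[Y_{t+1}\mid U_0,\dots,U_t]=\sum_{i\notin U_t}(1-v_t(i))\big(e^{W_t(i)/4+v_t(i)}-1\big)\le Y_t+h. \]
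Thus $\E\,Y_t\le Th$ for all $t\le T$. If some $i\notin U_t$ has $W_t(i)\ge L$, then $Y_t\ge100T^2h$. By Markov's inequality and a union bound over $t=1,\dots,T$, this happens with probability at most $1/100$.

Hence, with probability at least $0.99$, Lemma~\ref{lem:charge} applies and $f$ is constant on $\Orb(x,U_T)$. The output is therefore correct with probability at least $0.99\cdot0.64>0.63$. The majority of a constant number of runs has error at most $1/3$.
\end{proof}

\section{Promise sensitivity}\label{sec:sens}

We now let $X\subseteq\{0,1\}^n$ be arbitrary and use the measures of~\cite{HKMP}. The promise sensitivity $\ps(f)$ is the maximum, over $x\in X$, of the number of bits whose flip either changes $f(x)$ or leaves $X$. The measure $\bs'(f)$ counts disjoint blocks with this property, while $\bs(f)$ counts only disjoint blocks which stay in $X$ and change the value. A partial assignment is a $\{b,*\}$-certificate if $f=b$ on all inputs of $X$ consistent with it. Finally, $\Cert(f)$ is the least $k$ such that every $x\in X$ is consistent with an $\{f(x),*\}$-certificate of size at most $k$.

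It is remarked in~\cite[Section~3]{HKMP} that domains with few undefined neighbors at each input admit no speedup. The criteria proved there require a bound on $\bs'(f)$ or a further hypothesis on certificates. The following theorem needs neither.

\begin{theorem}\label{thm:sens}
For every partial Boolean function $f$,
\[ \D(f)\le\ps(f)\,\Cert(f)^2\le\bs(f)^2\,\ps(f)^3=O\big(\Q(f)^4\,\ps(f)^3\big). \]
\end{theorem}
\begin{proof}
Let $\rho$ record the answers so far. While $f$ takes both values on inputs consistent with $\rho$, consider the $\{1,*\}$-certificates of size at most $\Cert(f)$ which are consistent with $\rho$. Each has a nonempty unqueried part. Choose a maximal family of them with pairwise disjoint unqueried parts, and query these parts. Every surviving certificate loses an unqueried position, so there are at most $\Cert(f)$ rounds.

We claim that each family has at most $\ps(f)$ members. Their union is a partial assignment $\alpha$. Among the $0$-inputs consistent with $\rho$, choose $y$ with the fewest disagreements with $\alpha$. It disagrees with each member at some unqueried position, and these positions are distinct. By minimality, flipping any one of them gives a string which is not a $0$-input. This proves the claim and the first inequality. The rest follows from $\Cert(f)\le\bs(f)\,\ps(f)$~\cite[Section~3]{HKMP} and $\bs(f)=O(\Q(f)^2)$~\cite{BBC}.
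\end{proof}

The measures $\ps$ and $\bs'$ can be far apart. If we remove the indicator vectors of $\lfloor n/3\rfloor$ disjoint triples from the domain of a dictator function, then $\ps(f)\le2$ and $\bs'(f)\ge\lfloor n/3\rfloor$.

\appendix
\section{Proof of the simulation lemma}\label{app:sim}

We prove Lemma~\ref{lem:sim}. We first compare a random permutation with Zhandry's compressed oracle~\cite{Zha}, using representation theory in the spirit of~\cite{Ros,CM}. We then implement the reflections in that oracle from copies of a state, as in~\cite{JLS}. These copies play the role of the sample. Let $N=|I|\ge3200^2q^4$ and $\delta=4q^2/N$.

\subsection{Levels}

The symmetric group on $I$ acts unitarily on $\mathcal L$ by $(\sigma g)(\pi)=g(\pi\circ\sigma)$. For $A\subseteq I$, let $E_A$ be the average over the permutations fixing $A$ pointwise. It is the orthogonal projector onto functions of $\pi|_A$. Let $P_k$ project onto the isotypic components of the partitions $\lambda\vdash N$ with $\lambda_1=N-k$.

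Fix $i\in I$. Define $P_k'$ in the same way for the subgroup fixing $i$, using partitions of $N-1$ with first row $N-1-k$. Each $P_k$ commutes with each $P'_j$. By the branching rule~\cite{Sagan}, $P_kP'_j=0$ unless $j\in\{k-1,k\}$. We set $P'_{-1}=0$.

\begin{claim}\label{clm:frame}
Let $k\le q$. If $|A|<k$, then $E_AP_k=0$. If $g=P_kg$, then
\[ \norm g^2\le\sum_{|A|=k}\norm{E_Ag}^2\le(1+\delta)\norm g^2. \]
The same holds with $P'_k$ in place of $P_k$ and $E_{A\cup\{i\}}$ in place of $E_A$, for $A\subseteq I\setminus\{i\}$.
\end{claim}
\begin{proof}
Let $\lambda_1=N-k$, and let $\bar\lambda$ be $\lambda$ without its first row. By the branching rule, the rank of $E_A$ on the irreducible representation $\lambda$ is the number of standard tableaux of shape $\lambda$ with $1,\dots,N-|A|$ in the first row. This is $0$ if $|A|<k$, and $\dim\bar\lambda$ if $|A|=k$. The operator $\sum_{|A|=k}E_A$ is central. Taking traces, it acts on $\lambda$ as the scalar $\binom Nk\dim\bar\lambda/\dim\lambda$.

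A standard tableau is determined by its lower rows, so $\dim\lambda\le\binom Nk\dim\bar\lambda$. Every standard filling of the lower rows with numbers larger than $k$ extends to a standard tableau, so
\[ \dim\lambda\ge\binom{N-k}k\dim\bar\lambda\ge\Big(1-\frac{k^2}N\Big)\binom Nk\dim\bar\lambda. \]
Thus the scalar lies in $[1,1+\delta]$. The same calculation applies to the subgroup, because $(1-q^2/(N-1))^{-1}\le1+\delta$.
\end{proof}

\subsection{Compression}

A \emph{cell} is a space with orthonormal basis $\{\ket a:a\in I\}\cup\{\ket\bot\}$, where $\bot$ means blank. The \emph{database} $\mathcal D$ has one cell for each position in $I$. For a function $g$ of $\pi|_A$, define
\[ e_A(g)=\sqrt{\frac{(N-|A|)!}{N!}}\sum_{\text{injective }a:A\to I}g(a)\,\ket a_A\ket{\bot\cdots\bot}_{I\setminus A}. \]
The maps $e_A$ are isometries with mutually orthogonal images. Define maps from $\mathcal L$ to $\mathcal D$ by
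\[ Kg=\sum_{|A|\le q}e_A\big(E_AP_{|A|}g\big),\qquad K_ig=\sum_{i\notin A,\ |A|<q}e_{A\cup\{i\}}\big(E_{A\cup\{i\}}P'_{|A|}g\big). \]
By Claim~\ref{clm:frame}, $\norm K^2\le1+\delta$.

Let $\ket u=N^{-1/2}\sum_{a\in I}\ket a$ and $\ket\theta=(\ket\bot-\ket u)/\sqrt2$. Let $C_i$ act on cell $i$ as $\id-2\ket\theta\langle\theta|$. It exchanges $\ket\bot$ with $\ket u$ and fixes all vectors orthogonal to both. Let $\Lambda_i$ project onto the basis states with fewer than $q$ nonblank database cells other than cell $i$.

\begin{claim}\label{clm:compress}
$\norm{\Lambda_iC_iK-K_i}\le2\sqrt\delta$.
\end{claim}
\begin{proof}
In the next two displays, $A$ ranges over the subsets of $I\setminus\{i\}$ with $k=|A|<q$. We have
\[ \Lambda_iKg=\sum_A\Big(e_A(E_AP_kg)+e_{A\cup\{i\}}(E_{A\cup\{i\}}P_{k+1}g)\Big). \]
In the second term, cell $i$ is orthogonal to $\ket\bot$. It is also orthogonal to $\ket u$, since $E_AP_{k+1}=0$. So $C_i$ fixes that term. In the first term, $C_i$ puts $\ket u$ in cell $i$. For any function $g_0$ of $\pi|_A$, the inner product of $C_ie_A(g_0)$ and $e_{A\cup\{i\}}(g_0)$ is $\sqrt{1-k/N}\,\norm{g_0}^2$. Their squared distance is therefore at most $(2k/N)\norm{g_0}^2\le(\delta/2)\norm{g_0}^2$. Terms with different $A$ are orthogonal. By Claim~\ref{clm:frame}, the vector $\Lambda_iC_iKg$ is thus within $\sqrt\delta\norm g$ of
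\begin{equation}\label{eq:mid}
\sum_Ae_{A\cup\{i\}}\big(E_AP_kg+E_{A\cup\{i\}}P_{k+1}g\big).
\end{equation}

We now compare \eqref{eq:mid} with $K_ig$. Fix $k$, and split $P_kg$ into the orthogonal parts $g'=P'_kP_kg$ and $g''=P'_{k-1}P_kg$. Since $E_{A\cup\{i\}}P'_{k+1}=0$, the branching rule gives
\[ E_{A\cup\{i\}}P'_kg=E_{A\cup\{i\}}g'+E_{A\cup\{i\}}P_{k+1}g. \]
So the two terms indexed by $A$ differ by the image of $E_Ag''-(E_{A\cup\{i\}}-E_A)g'$. The two parts of this difference are orthogonal, and its squared norm is
\begin{equation}\label{eq:term}
\norm{E_Ag''}^2+\norm{E_{A\cup\{i\}}g'}^2-\norm{E_Ag'}^2.
\end{equation}
We sum each of these three terms over the $k$-sets $A$ avoiding $i$, using Claim~\ref{clm:frame}.
\begin{itemize}
\item Over all $k$-sets, the first sums to at most $(1+\delta)\norm{g''}^2$. The sets containing $i$ contribute at least $\norm{g''}^2$, since $g''=P'_{k-1}g''$. This leaves at most $\delta\norm{g''}^2$.
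\item The second sums to at most $(1+\delta)\norm{g'}^2$, since $g'=P'_kg'$.
\item Over all $k$-sets, $\norm{E_Ag'}^2$ sums to at least $\norm{g'}^2$. The sets containing $i$ contribute nothing, since $g'=P'_kg'$.
\end{itemize}
Hence \eqref{eq:term} sums to at most $\delta\norm{P_kg}^2$. Summing over $k$ shows that \eqref{eq:mid} is within $\sqrt\delta\norm g$ of $K_ig$.
\end{proof}

Let $m:I\to\mathbb C$ take values of modulus $1$. We also write $m$ for multiplication by $m(\pi(i))$ on $\mathcal L$. Let $\widehat m$ act on cell $i$ by $\ket a\mapsto m(a)\ket a$, fixing $\ket\bot$. The operator $m$ commutes with every permutation fixing $i$, and hence with $E_{A\cup\{i\}}$ and $P'_k$. Thus $\widehat mK_i=K_im$. Since $\Lambda_i$ commutes with $C_i$ and $\widehat m$, and $C_i^2=\id$, Claim~\ref{clm:compress} gives
\begin{equation}\label{eq:inter}
\norm{\Lambda_i(C_i\widehat mC_iK-Km)}=\norm{\widehat m\,\Lambda_iC_iK-\Lambda_iC_iK\,m}\le4\sqrt\delta.
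\end{equation}

\subsection{The simulated run}

Let $\mathcal K$ consist of the database and $r$ further cells, and let $\Theta=\ket\theta^{\otimes r}$. Let $\widetilde C_i=\id-2\,\mathrm{Sym}_i$, where $\mathrm{Sym}_i$ averages over all permutations of cell $i$ and the $r$ new cells. If $v\in\mathcal D$ has $\ket\theta$ in cell $i$, then $\mathrm{Sym}_i$ fixes $v\otimes\Theta$. If cell $i$ of $v$ is orthogonal to $\ket\theta$, then $\norm{\mathrm{Sym}_i(v\otimes\Theta)}^2=\norm v^2/(r+1)$. Hence, for all $v\in\mathcal D$,
\[ \norm{\widetilde C_i(v\otimes\Theta)-(C_iv)\otimes\Theta}\le2\norm v/\sqrt r. \]
Let $\overline Kg=Kg\otimes\Theta$ and $J=\overline K^\dagger$, so that $\norm J\le\sqrt{1+\delta}\le1.01$. Applying the last display twice and then \eqref{eq:inter},
\[ \norm{\Lambda_i(\widetilde C_i\widehat m\widetilde C_i\overline K-\overline Km)}\le4\sqrt\delta+\frac6{\sqrt r}\le\frac1{200q}. \]
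Replacing $m$ by its complex conjugate and taking adjoints yields
\begin{equation}\label{eq:adjoint}
\norm{(J\widetilde C_i\widehat m\widetilde C_i-mJ)\Lambda_i}\le\frac1{200q}.
\end{equation}

Define a unitary $\widetilde O$ on $\mathcal W\otimes\mathcal K$, controlled by the query $\ket{i,c}$. For $i\in U$, it applies the phase $\omega^{cx_i}$. For $i\in I$, it applies $\widetilde C_i\widehat m\widetilde C_i$ with $m(a)=\omega^{cx_a}$. On the same query, the true oracle $O$ applies exactly the operator $m$. Let
\[ \varphi_0=\psi_0\otimes\ket{\bot\cdots\bot}\otimes\Theta,\qquad\varphi_{t+1}=G_t\widetilde O\varphi_t. \]

Let $\mathcal K_S$ be spanned by the basis states whose nonblank cells, among all $N+r$, hold exactly the multiset $S$. Every operation above preserves $\mathcal W\otimes\mathcal K_S$. So we may write $\varphi_t=\sum_S\sqrt{\Pr[S]}\,\varphi_t^S$ with unit vectors $\varphi_t^S$. Here $S$ is distributed as the nonblank outcomes of measuring $\Theta$, which are $r$ independent draws, each blank with probability $1/2$ and otherwise uniform in $I$. On $\mathcal K_S$, the operator $\widehat m$ involves $x_a$ only for $a\in S$. This proves Item~1 of Lemma~\ref{lem:sim}.

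For Item~2, let $\Gamma$ project onto $\bigoplus_{S\in\mathcal E}\mathcal K_S$, so that $\chi_t=(\id\otimes J)\Gamma\varphi_t$. The vector $K^\dagger\ket{\bot\cdots\bot}$ is the constant function $1$, and the projection of $\Theta$ onto the outcomes in $\mathcal E$ has inner product $\Pr[\mathcal E]$ with $\Theta$. Thus $\chi_0=\Pr[\mathcal E]\Psi_0$. Next, $\Gamma$ commutes with $G_t$ and $\widetilde O$, so
\[ \chi_{t+1}-G_tO\chi_t=G_t\big((\id\otimes J)\widetilde O-O(\id\otimes J)\big)\Gamma\varphi_t. \]
Each query changes at most one database cell. For $t<q$, the vector $\Gamma\varphi_t$ is therefore fixed by every $\Lambda_i$, and it has norm at most $1$. The operator in parentheses is block diagonal in $\ket{i,c}$ and vanishes for $i\in U$. Applying \eqref{eq:adjoint} to each remaining block bounds the norm by $1/(200q)$, completing the proof.\qed

\end{document}
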